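\documentclass[11pt]{article}

\title{$O(n^{\varepsilon})$-Space Algorithm for the Grid and Planar Graph Reachability Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{algorithm,algorithmic,enumitem,amsthm,amsfonts,amsmath,geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\tldO}{\widetilde{O}}
\newcommand{\anc}{\operatorname{anc}}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\maketitle

\begin{abstract}
Given a directed graph with $n$ vertices and two vertices $s$ and $t$, the reachability problem asks whether some directed path leads from $s$ to $t$.
For grid graphs, Ashida and Nakagawa solved it in polynomial time and $\tldO(n^{1/3})$ space,\footnote{Space is measured in bits, and $\tldO$ hides factors polylogarithmic in $n$. All algorithms are deterministic.}
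and Jain and Tewari lowered the space to $O(n^{1/4+\eps})$.
For planar graphs the best previous bound is $\tldO(\sqrt n)$.
We show that for every constant $\eps>0$, reachability in directed grid graphs, and indeed in all directed planar graphs, can be decided in polynomial time and $O(n^{\eps})$ space.
The running time is $n^{O(1/\eps)}$.
\end{abstract}

\section{Introduction}

Deciding whether a vertex $t$ can be reached from a vertex $s$ is the central problem of space-bounded computation.
It is NL-complete for directed graphs, while for undirected graphs it lies in L by Reingold's theorem \cite{reingold}.
In the directed case, breadth first search (BFS) is fast but needs linear space.
Savitch's algorithm \cite{savitch} needs only $O(\log^2 n)$ space but takes $n^{O(\log n)}$ time.
Wigderson \cite{wigderson} asked whether polynomial time can be combined with $O(n^{1-\delta})$ space for some $\delta>0$.
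For general graphs this is unresolved, and the best bound is the $n/2^{\Omega(\sqrt{\log n})}$ of Barnes, Buss, Ruzzo and Schieber \cite{bbrs}.

More is known under topological restrictions.
All bounds in this paragraph hold together with polynomial time.
For planar graphs, Imai et al.\ \cite{imai} obtained $O(n^{1/2+\eps})$ space, and Asano et al.\ \cite{aknw} obtained $\tldO(\sqrt n)$ space.
For grid graphs, Asano and Doerr \cite{ad} obtained $O(n^{1/2+\eps})$ space.
Ashida and Nakagawa \cite{an} reached $\tldO(n^{1/3})$ by replacing blocks of the grid with small planar gadgets.
Jain and Tewari \cite{jt} then reached $O(n^{1/4+\eps})$ by means of pseudoseparators, which to our knowledge is the best bound so far.
Space $O(n^\eps)$ for every $\eps>0$ has been achieved for special acyclic graphs.
Chakraborty and Tewari \cite{ct} did so for layered planar graphs, and Stolee and Vinodchandran \cite{sv} for acyclic graphs with $O(n^\eps)$ sources embedded on a surface of genus $O(n^\eps)$.

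In this paper we obtain $O(n^\eps)$ space and $n^{O(1/\eps)}$ time for \emph{all} directed planar graphs.
Thus the exponents $1/4$ for grid graphs and $1/2$ for planar graphs are both replaced by an arbitrarily small constant.

Our algorithm builds on several earlier ideas.
Separators made of paths of a spanning tree go back to Lipton and Tarjan \cite{lt}.
Thorup \cite{thorup} used directed paths as separators, together with the fact that the part of a directed path reachable from a vertex is determined by its first vertex.
The levels of \cite{an} and the pseudoseparator edges of \cite{jt} save space in a similar way.
Reducing the number of sources of a planar graph in stages appears in the parallel algorithms of Kao and Klein \cite{kk}, and directed spanning forests with few trees underlie \cite{abcdr,sv}.
Two further debts are noted in Section~\ref{sec:sep}.
Our contribution is a transformation that divides the number of directed paths in a separator by $k$, uses only $k^{O(1)}\log n$ space, and can be applied again to its own output.

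The main proof uses only the following two algorithms as black boxes.

\begin{theorem}[\cite{reingold,am}]\label{thm:tools}
There is a log-space algorithm that decides whether two vertices of an undirected graph are connected.
There is a log-space algorithm that, given a planar graph, outputs a plane embedding of it, in the form of the cyclic order of the edges around each vertex.
\end{theorem}

\section{Preliminaries and an Outline of the Algorithm}

The input is a directed graph $G=(V,E)$ with $n\ge2$ vertices, without loops or repeated edges, whose underlying undirected graph is planar.
Both $(u,v)$ and $(v,u)$ may be edges.
This includes \emph{grid graphs}, in which the vertices are the points of a square grid and edges join only points at distance one.
Paths are simple and may consist of a single vertex.
The \emph{inner vertices} of a path are those other than its ends.
Undirected graphs are simple unless they are called multigraphs.
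We write $H[U]$ for the subgraph of $H$ induced by $U$, and $H-U$ for $H[V(H)\setminus U]$.

A \emph{rooted forest} is a forest with one root in each tree.
The \emph{root path} of a vertex $v$ is the tree path from its root to $v$, and the vertices on it, including $v$, are the \emph{ancestors} of $v$.
For a rooted forest $F$ and $Y\subseteq V(F)$, let $\anc_F(Y)$ be the set of all ancestors of vertices of $Y$.
An \emph{out-forest} of $G$ is a rooted forest on a subset of $V$ such that $(u,v)\in E$ whenever $u$ is the parent of $v$.
Its root paths are directed paths of $G$.

\medskip\noindent
\underline{Computational Model}

\medskip\noindent
We use Turing machines with read-only input and write-only output, and count only the work tapes as space.
Our algorithm is a chain of subroutines whose outputs are too long to be stored, so they are recomputed on demand.
Since the length of the chain matters, we record the cost of this standard method.

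\begin{lemma}\label{lem:compose}
Let $A_1,\ldots,A_d$ be taken from a fixed finite set of machines, and let the output of each be the input of the next.
Suppose that the input of $A_1$ has length at most $\tau$, where $\tau\ge2$, and that each $A_i$ uses at most $\tau$ time and $\sigma$ space on the input it receives.
Then the output of $A_d$ can be computed in $\tau^{O(d)}$ time and $O(d(\sigma+\log\tau))$ space.
\end{lemma}

\begin{proof}
Simulate $A_d$.
When $A_i$ with $i>1$ needs an input symbol, suspend it and rerun $A_{i-1}$, discarding its output until that symbol appears.
We keep a stack of at most $d$ configurations, each with $O(1)$ counters of $O(\log\tau)$ bits.
One run of $A_i$ causes at most $\tau$ runs of $A_{i-1}$.
\end{proof}

Throughout, $k$ is an integer parameter with $2\le k\le n$.
A subroutine is \emph{$k$-efficient} if it uses $n^{O(1)}$ time and $O(k^5\log n)$ space, where \emph{the hidden constants do not depend on $k$}.
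Log-space subroutines on inputs of length $n^{O(1)}$ are $k$-efficient.
By Lemma~\ref{lem:compose}, so is a chain of a constant number of $k$-efficient subroutines.
So is a loop that makes $n^{O(1)}$ calls to such a subroutine and reuses its space.

By Theorem~\ref{thm:tools} we can list the components of an undirected multigraph in log-space.
We can also find a spanning tree of each component: keep an edge if its ends are not connected by earlier edges.
Parents, ancestors and tree paths are then obtained from connectivity tests.
We use these operations without further mention.

We often turn a list of edges into a forest.
A list of directed edges, possibly with repetitions, is \emph{grounded} at a vertex set $Z$ if the tail of each edge is in $Z$ or is the head of an earlier edge.

\begin{lemma}\label{lem:list}
Given a list grounded at $Z$, keep for each head $v\notin Z$ the first edge entering $v$, and make its tail the parent of $v$.
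This gives, in log-space, a rooted forest with root set $Z$ whose vertices are those of $Z$ and all the heads in the list.
\end{lemma}

\begin{proof}
The tail of a kept edge is in $Z$ or is entered by a kept edge that comes earlier in the list.
Hence following parents always leads to $Z$.
A scan of the list tells whether an edge is kept.
\end{proof}

\medskip\noindent
\underline{Outline of the Algorithm}

\medskip\noindent
We maintain an out-forest $F$ that contains every vertex reachable from $s$, and a set $M$ of \emph{marked} vertices with at least one in each tree.
The set $X=\anc_F(M)$ plays the role of a separator.
It may have many vertices, but it is a union of $|M|$ directed paths.
We also maintain a table that supplies a path from $u\in V(F)$ to $v$ whenever there is one with no inner vertex in $X$.
At the start every vertex is a marked root, and the table is just the edge set.
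One round consists of three steps.

\begin{enumerate}
\item Choose about $|M|/k$ root paths of $F$, with union $X'$, such that after removing $X'$ each component has $O(k^5)$ marked vertices. The ends of these paths are the new marks.
\item Compute the table for $X'$ from the table for $X$. Inside one component, $X$ is covered by $O(k^5)$ directed paths, and a search has to remember only one position on each.
\item Keep the part of $F$ on $X'$ and regrow the rest of the forest from $X'$ with the new table. Vertices not reachable from $X'$ are dropped.
\end{enumerate}

After $\lceil\log n/\log k\rceil$ rounds only $s$ is marked, and $F$ is a single tree that spans the vertices reachable from $s$.
The forests, marks and tables are never stored; they are passed on by Lemma~\ref{lem:compose}.
This yields the following trade-off.

\begin{theorem}\label{thm:tradeoff}
There is an algorithm that takes an $n$-vertex directed planar graph $G$, a vertex $s$ and an integer $2\le k\le n$, and outputs a directed tree in $G$ rooted at $s$ that contains exactly the vertices reachable from $s$.
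It uses $n^{O(\log n/\log k)}$ time and $O(k^5\log^2 n/\log k)$ space.
\end{theorem}

Taking $k$ to be a small power of $n$ gives our main theorem.

\begin{theorem}\label{thm:main}
For every constant $0<\eps\le1$, reachability in $n$-vertex directed planar graphs, and in particular in directed grid graphs, can be decided simultaneously in $n^{O(1/\eps)}$ time and $O(n^\eps)$ space.
\end{theorem}

Section~\ref{sec:sep} treats step 1, the only step that uses planarity.
Section~\ref{sec:apply} treats steps 2 and 3 and proves both theorems.

\section{Graph Separation}\label{sec:sep}

In this section graphs are undirected, and all graph sizes, weights and integer parameters are $n^{O(1)}$.

\begin{definition}
Let $F$ be a spanning rooted forest of a graph $H$, and let $M\subseteq V(H)$.
A set $Y\subseteq V(H)$ is an \emph{$(F,M,r)$-path separator} of $H$ if every component of $H-\anc_F(Y)$ contains at most $r$ vertices of $M$.
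Its \emph{size} is $|Y|$.
\end{definition}

Our goal is a path separator of size at most $|M|/(2k)$ with $r=O(k^5)$, when $H$ is planar and $M$ meets every tree of $F$.
We first translate path separators of $H$ into ordinary separators of an auxiliary ``face graph''.
Next we show how to find ordinary separators of a planar graph in small space.
Finally we apply this to a compressed face graph with only $O(|M|)$ vertices.

\subsection{Face Graph}

We call the vertices of the face graph \emph{nodes}.
The weight of a subgraph is the sum of the weights of its nodes.

\begin{lemma}\label{lem:face}
Let $H$ be a connected planar graph with at least two vertices, $F$ a spanning rooted forest of $H$ with $q$ trees, and $M\subseteq V(H)$.
In log-space we can construct a connected planar multigraph $K$ with node weights, and a set $Y(f)\subseteq V(H)$ of size at most $3$ for each node $f$, with the following properties.
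\begin{enumerate}[label=(\alph*)]
\item A spanning tree of $K$ omits exactly $q-1$ edges.
\item Every weight is $0$, $1$ or $2$, and the total weight is $|M|$.
\item If $D\subseteq V(K)$ and every component of $K-D$ has weight at most $r$, then $Y(D)=\bigcup_{f\in D}Y(f)$ is an $(F,M,r)$-path separator of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $H$ in the sphere.
Since $H$ is connected, each face is a disc bounded by a closed walk.
Put a new vertex in each face and join it to every corner of that face.
A vertex that occurs several times on the walk receives several edges.
The result is a connected, loopless, embedded multigraph $\Delta$.
Each face of $\Delta$ is a triangle with one new vertex and two vertices of $H$, and these faces correspond to the sides of the edges of $H$.
Extend $F$ to a spanning rooted forest $F^+$ of $\Delta$ by attaching each new vertex as a leaf through one of its edges.
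Then $F^+$ also has $q$ trees.

The \emph{face graph} $K$ has the faces of $\Delta$ as nodes.
For each edge of $\Delta$ that is not in $F^+$, it has an edge between the faces on the two sides.
It is a subgraph of the dual of $\Delta$, so it is planar.
Let $Y(f)$ consist of the two vertices of $H$ on $f$ and the parent of the new vertex on $f$.
Assign each vertex of $M$ to one face incident with it, and let the weight of a face be the number of vertices assigned to it.
This gives (b).
The construction only requires walking along the faces of $H$, so it takes log-space.

For $D\subseteq V(K)$, let $X^+$ be the set of all ancestors in $F^+$ of the vertices of the faces in $D$.
We claim:
\begin{quote}
$(*)$ If $v\in V(\Delta)\setminus X^+$, then all faces incident with $v$ lie in one component of $K-D$.
\end{quote}
We use induction on the number of descendants of $v$ in $F^+$.
Since $v\notin X^+$, no face incident with $v$ is in $D$, and no child of $v$ is in $X^+$.
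Consider the faces around $v$ in cyclic order.
Two consecutive ones are the two sides of an edge $e$ at $v$.
If $e\notin F^+$, they are adjacent in $K-D$.
If $e$ is the forest edge to a child $w$, both are incident with $w$, so by induction they lie in one component.
At most one edge at $v$ is of neither kind, namely the forest edge to its parent.
A cycle stays connected when one link is removed, and $(*)$ follows.

Adjacent vertices of $\Delta$ share a face.
Hence $(*)$ implies that all faces incident with a connected subgraph of $\Delta-X^+$ lie in one component of $K-D$.
For $D=\emptyset$ this shows that $K$ is connected.
By Euler's formula,
\[
|E(K)|=|E(\Delta)|-(|V(\Delta)|-q)=|V(K)|-2+q,
\]
which gives (a).

For (c), note that $X^+\cap V(H)=\anc_F(Y(D))$.
So each component $C$ of $H-\anc_F(Y(D))$ is a connected subgraph of $\Delta-X^+$.
All vertices of $M$ in $C$ are therefore assigned to faces in a single component of $K-D$, and there are at most $r$ of them.
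\end{proof}

When $q$ is small, $K$ is almost a tree, and trees are easy to separate.

\begin{lemma}\label{lem:tree}
Given a tree $T$ with nonnegative integer vertex weights of sum $\omega$ and an integer $r\ge1$, we can find in log-space a set $D$ of at most $\omega/r$ vertices such that every component of $T-D$ has weight less than $r$.
\end{lemma}

\begin{proof}
Root $T$, let $w(v)$ be the weight of the subtree of $v$, and put
\[
\delta(v)=\lfloor w(v)/r\rfloor-\sum_{c\text{ child of }v}\lfloor w(c)/r\rfloor .
\]
These are nonnegative integers with sum $\lfloor\omega/r\rfloor$.
Hence $D=\{v\mid\delta(v)>0\}$ has at most $\omega/r$ elements.
Let $C$ be a component of $T-D$ with top vertex $v$, and let $c_1,\ldots,c_j$ be the vertices outside $C$ whose parents are in $C$.
Summing $\delta$ over $C$ gives $\lfloor w(v)/r\rfloor=\sum_i\lfloor w(c_i)/r\rfloor$.
So $C$ has weight
$w(v)-\sum_i w(c_i)\le w(v)-r\lfloor w(v)/r\rfloor<r$.
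\end{proof}

\begin{lemma}\label{lem:weak}
Given a planar graph $H$, a spanning rooted forest $F$ with $q$ trees, a set $M\subseteq V(H)$ and an integer $r\ge1$, we can find in log-space an $(F,M,r)$-path separator of size at most $3(q+|M|/r)$.
\end{lemma}

\begin{proof}
The bound is additive over the components of $H$, and a component with one vertex needs no separator.
So assume that Lemma~\ref{lem:face} applies, and let $T$ be a spanning tree of $K$.
Let $D$ consist of the set given by Lemma~\ref{lem:tree} for $T$, together with one end of each of the $q-1$ edges outside $T$.
Then $|D|\le q+|M|/r$, and every component of $K-D=T-D$ has weight less than $r$.
Output $Y(D)$.
\end{proof}

\subsection{Vertex Separator}

The term $q$ prevents Lemma~\ref{lem:weak} from reducing the number of trees.
However, the lemma lets us cut a planar graph into small components, in space that depends on the size of the components rather than that of the separator.
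Where balls grow slowly, we cut along their boundaries.
Where they grow quickly, we find a shallow forest with few roots and use Lemma~\ref{lem:weak}.
The use of bounded BFS neighborhoods and of forests grown from a few centers is modeled on the separator algorithms of Gazit and Miller \cite{gm} and Imai et al.\ \cite{imai}.
We choose the centers by pairwise independent sampling \cite{cg}, so that they need not be stored.

\begin{lemma}\label{lem:vertex}
Given a planar graph $J$ with $m$ vertices and an integer $h\ge2$, we can find a set $S$ of at most $52m/h$ vertices such that every component of $J-S$ has at most $h^5$ vertices.
This takes $n^{O(1)}$ time and $O(h^5\log n)$ space, with constants independent of $h$.
\end{lemma}

\begin{proof}
We treat the components of $J$ separately and skip those with at most $h^5$ vertices.
So assume that $J$ is connected and $m>h^5$.
Put $\ell=h^3$, and let $B(v,i)$ be the set of vertices at distance at most $i$ from $v$.
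Call $v$ \emph{dense} if $|B(v,3\ell)|>h^5$, and \emph{sparse} otherwise.
The set $S$ is the union of three sets $S_1$, $S_2$ and $S_3$.

\medskip\noindent
\emph{Step 1: sparse vertices.}
Apply Lemma~\ref{lem:tree} to a spanning tree of $J$, with unit weights and $r=\ell$.
We get a set $D$ with $|D|\le m/\ell$.
It is nonempty because $m\ge\ell$, and every vertex is within distance $\ell$ of it.
For each $c\in D$ with $|B(c,2\ell)|\le h^5$, take the least $i_c\in\{\ell+1,\ldots,2\ell\}$ such that at most $h^5/\ell=h^2$ vertices have distance exactly $i_c$ from $c$.
Such an index exists by averaging.
Put these vertices into $S_1$.
Then $|S_1|\le h^2m/\ell=m/h$.

Let $v\notin S_1$ be sparse, and take $c\in D$ within distance $\ell$ of $v$.
Since $B(c,2\ell)\subseteq B(v,3\ell)$, the index $i_c$ is defined.
A path from $v$ that avoids $S_1$ cannot leave $B(c,i_c-1)$.
Thus every component of $J-S_1$ that contains a sparse vertex has at most $h^5$ vertices.

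\medskip\noindent
\emph{Step 2: choosing roots.}
For dense $v$, let $N(v)$ be the set of the first $h^5$ vertices found by BFS from $v$.
Then $N(v)\subseteq B(v,3\ell)$.
Number the vertices $0,\ldots,m-1$, take a prime $p$ with $m\le p\le2m$, and let $\theta=\lceil p/h^4\rceil$.
Since $p\ge h^4$, the ratio $\rho=\theta/p$ satisfies $h^{-4}\le\rho\le2h^{-4}$.
For $a,b\in\{0,\ldots,p-1\}$ define
\[
R=\{v\in V(J)\mid (av+b)\bmod p<\theta\},\qquad
S_2=\{v\mid v\text{ is dense and }N(v)\cap R=\emptyset\}.
\]
If $a$ and $b$ are uniform and independent, the events $v\in R$ are pairwise independent and have probability $\rho$.
So $|N(v)\cap R|$ has mean $\rho h^5\ge h$, and its variance is at most its mean.
By Chebyshev's inequality it is zero with probability at most $1/h$.
Hence
\[
\mathbb{E}\bigl[\,h^3|R|+|S_2|\,\bigr]\le 2m/h+m/h=3m/h .
\]
We try all $p^2$ pairs $(a,b)$ and fix the first with $h^3|R|+|S_2|\le3m/h$.
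Then $|R|\le3m/h^4$ and $|S_2|\le3m/h$.

\medskip\noindent
\emph{Step 3: dense vertices.}
For each dense $v\notin S_2$, the BFS from $v$ gives a path with at most $3\ell$ edges from a vertex of $R$ to $v$.
Direct it toward $v$.
List the first edges of all these paths, then all their second edges, and so on.
This list is grounded at $R$.
Lemma~\ref{lem:list} turns it into a forest $F$ with root set $R$, whose vertex set $U$ contains every dense vertex outside $S_2$.
If the edge kept for a vertex is the $i$th edge of a path, then its tail is a root or has a kept edge from an earlier group of the list.
By induction that vertex has depth at most $i$.
So each root path of $F$ has at most $3\ell+1\le4h^3$ vertices.

Lemma~\ref{lem:weak} gives an $(F,U,h^4)$-path separator $Y$ of $J[U]$ with
$|Y|\le3(|R|+m/h^4)\le12m/h^4$.
Let $S_3=\anc_F(Y)$.
Then $|S_3|\le48m/h$.

\medskip
Altogether $|S|\le(1+3+48)m/h$.
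A component of $J-S$ with a sparse vertex has at most $h^5$ vertices by Step 1.
Any other component consists of dense vertices outside $S_2$.
It is then a connected subgraph of $J[U]-S_3$, so it has at most $h^4$ vertices.

Every BFS above, including the tests on ball sizes, can be stopped once $h^5+1$ vertices are found.
Storing them with their parents and distances takes $O(h^5\log n)$ space, and the time is polynomial in $m$ because $h^5<m$.
The searches are run one at a time, and everything else takes log-space.
The procedure is a chain of a constant number of such subroutines, so Lemma~\ref{lem:compose} gives the stated bounds.
\end{proof}

\subsection{Path Separator}

The face graph can be far larger than $|M|$, so we compress it before using Lemma~\ref{lem:vertex}.
The compressed graph is analogous to the Voronoi diagram whose separators are used by Marx and Pilipczuk \cite{mp}.
From now on we fix
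\[
h=2000k,\qquad r=2h^5=O(k^5).
\]

\begin{lemma}\label{lem:pathsep}
There is a $k$-efficient algorithm {\sf PathSeparator} that, given a planar graph $H$, a spanning rooted forest $F$ of $H$ and a set $M\subseteq V(H)$ meeting every tree of $F$, outputs an $(F,M,r)$-path separator of size at most $|M|/(2k)$.
\end{lemma}

\begin{proof}
As in Lemma~\ref{lem:weak}, we may assume that $H$ is connected and has at least two vertices.
The number $q$ of trees satisfies $1\le q\le|M|$.
Construct the face graph $K$ and a spanning tree $T$ of it.
Call a node a \emph{terminal} if it has positive weight or is an end of an edge outside $T$.
There is at least one terminal, and there are at most $|M|+2(q-1)\le3|M|$.

Let $T_0$ be the smallest subtree of $T$ containing all terminals.
Let $Q$ consist of the terminals and the nodes of degree at least $3$ in $T_0$.
Every leaf of $T_0$ is a terminal, and a tree has no more nodes of degree at least $3$ than leaves.
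Hence $|Q|\le6|M|$.
Define a graph $J$ on $Q$ by joining two distinct nodes if $K$ has a path between them with no inner node in $Q$.
Both $Q$ and $J$ are obtained in log-space by connectivity tests.

We check that $J$ is planar.
Let $K_0$ consist of $T_0$ and the edges of $K$ outside $T$.
The rest of $K$ consists of trees, each attached to $K_0$ by a single edge.
So every path of $K$ between nodes of $Q$ lies in $K_0$.
Every node of $K_0$ outside $Q$ has degree $2$ in $K_0$.
Thus $J$ arises from the planar multigraph $K_0$ by suppressing these nodes and discarding loops and repeated edges.

Apply Lemma~\ref{lem:vertex} to $J$ and $h$, and let $D\subseteq Q$ be the result.
A path of $K-D$ between two nodes of $Q$, when cut at its nodes in $Q$, gives a path of $J-D$.
Hence each component of $K-D$ contains at most $h^5$ nodes of $Q$.
These have weight at most $2$ and all other nodes have weight $0$, so the component has weight at most $2h^5=r$.
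By Lemma~\ref{lem:face}(c), $Y(D)$ is an $(F,M,r)$-path separator.
Its size is at most
\[
3|D|\le\frac{3\cdot52\cdot6\,|M|}{h}=\frac{936\,|M|}{2000k}\le\frac{|M|}{2k}.
\]
We have chained a constant number of $k$-efficient subroutines.
\end{proof}

\section{Apply {\sf PathSeparator} to a Directed Graph}\label{sec:apply}

We return to the directed graph $G=(V,E)$ and the start vertex $s$.
A directed path is \emph{$X$-free} if none of its inner vertices is in $X$.
A \emph{path table} $\Pi$ assigns to each pair $(u,v)\in V\times V$ either a directed path of $G$ from $u$ to $v$ or the symbol $\bot$.
The following object is passed from round to round.

\begin{definition}\label{def:skeleton}
A \emph{skeleton} is a triple $(F,M,\Pi)$ satisfying the following conditions, where $W=V(F)$ and $X=\anc_F(M)$.
\begin{enumerate}[label=(S\arabic*)]
\item $F$ is an out-forest of $G$, $s$ is one of its roots, and no edge of $G$ goes from $W$ to $V\setminus W$.
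\item $s\in M\subseteq W$, and $M$ meets every tree of $F$.
\item $\Pi$ is a path table, and $\Pi(u,v)\ne\bot$ whenever $u\in W$ and $G$ has an $X$-free path from $u$ to $v$.
\end{enumerate}
\end{definition}

\noindent{\bf Remark.}
The path $\Pi(u,v)$ need not itself be $X$-free, and the table may have more entries than (S3) requires.
Since paths are simple, every skeleton can be written with $O(n^3\log n)$ bits, regardless of the round that produces it.

\medskip
Fix a skeleton $(F,M,\Pi)$, with $W$ and $X$ as above.
We construct the next skeleton $(F',M',\Pi')$.

\subsection{New Marks}

Let $H$ be the underlying undirected graph of $G[W]$.
It is planar, $F$ is a spanning rooted forest of it, and $M$ meets every tree.
Let $Y$ be the output of {\sf PathSeparator} on $H$, $F$ and $M$, and put
\[
M'=Y\cup\{s\},\qquad X'=\anc_F(M').
\]
If $|M|\ge2$, then $|Y|\le|M|/(2k)\le(|M|-1)/k$.
If $|M|=1$, then $Y$ is empty.
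In both cases
\begin{equation}\label{eq:shrink}
|M'|-1\le(|M|-1)/k .
\end{equation}
The next lemma is the reason why a search can be done in small space.

\begin{lemma}\label{lem:cover}
Let $C$ be the vertex set of a component of $H-X'$.
Then $|M\cap C|\le r$, and every vertex of $X\cap C$ lies on the root path in $F$ of some vertex of $M\cap C$.
\end{lemma}

\begin{proof}
The first claim holds because $X'\supseteq\anc_F(Y)$.
A vertex $x\in X\cap C$ is an ancestor of some $z\in M$.
If a vertex of the tree path from $x$ to $z$ were in $X'$, then its ancestor $x$ would be in $X'$ too.
So this path lies in $H-X'$, and $z\in C$.
\end{proof}

\subsection{New Table}

Algorithm~\ref{alg:search} looks for a path from $u\in W$ to $v$ through one component $C$ of $H-X'$.
The set $A$ of reached vertices consists of $u$ and one suffix of each root path from Lemma~\ref{lem:cover}.
It is represented by the lengths of these suffixes.

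\begin{algorithm}[ht]
\caption{{\sf Search}$(u,v,C)$}\label{alg:search}
\begin{algorithmic}[1]
\REQUIRE Vertices $u\in W$ and $v\in V$, and the vertex set $C$ of a component of $H-X'$.
\ENSURE Write a list of edges of $G$, and report success or failure.
\STATE let $z_1,\ldots,z_m$ be the vertices of $M\cap C$, and let $P_j$ be the root path of $z_j$ in $F$
\STATE $b_j\leftarrow0$ for all $j$; throughout, $A$ consists of $u$ and the last $b_j$ vertices of each $P_j$
\WHILE{there are $x\in A$, an index $j$ and $y\in V(P_j)\setminus A$ with $\Pi(x,y)\ne\bot$}
\STATE take the first such triple $(x,j,y)$
\STATE write the edges of $\Pi(x,y)$, and then those of $P_j$ from $y$ to $z_j$, in path order
\STATE $b_j\leftarrow$ the number of vertices of $P_j$ from $y$ to $z_j$
\ENDWHILE
\IF{there is $x\in A$ with $\Pi(x,v)\ne\bot$}
\STATE write the edges of $\Pi(x,v)$ for the first such $x$, and report success
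\ELSE
\STATE report failure
\ENDIF
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:search}
{\sf Search} is $k$-efficient.
If it succeeds, a directed path of $G$ from $u$ to $v$ can be computed from its output in log-space.
It succeeds whenever $G$ has a path from $u$ to $v$ whose inner vertices all lie in $C$.
\end{lemma}

\begin{proof}
At line 4 we have $y\notin A$, so $y$ precedes the current suffix of $P_j$.
Hence line 6 increases $b_j$, and $A$ gains $y$ and loses nothing.
The loop is therefore executed at most $n$ times.
We store the $m\le r$ pairs $(z_j,b_j)$ and $O(1)$ further vertices and counters, in $O(k^5\log n)$ bits.
Membership in $P_j$ and in $A$ is tested by following parents from the vertices $z_j$, and $\Pi$ is read from the input.
So the algorithm is $k$-efficient.

Every written edge is an edge of $G$, since $F$ is an out-forest and $\Pi$ is a path table.
By induction on the iterations, the list is grounded at $\{u\}$, and each vertex of $A$ is $u$ or the head of a written edge.
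On success the final list is still grounded at $\{u\}$, and $v$ is $u$ or a head.
Lemma~\ref{lem:list} then gives a tree rooted at $u$, in which the root path of $v$ is the required path.

Now suppose that $G$ has a path from $u$ to $v$ with all inner vertices in $C$.
Let $x_1,\ldots,x_p$ be its inner vertices that belong to $X$, in order, and let $x_0=u$ and $x_{p+1}=v$.
For $0\le i\le p$ we have $x_i\in W$, and the subpath from $x_i$ to $x_{i+1}$ is $X$-free.
So $\Pi(x_i,x_{i+1})\ne\bot$ by (S3).
Consider $A$ when the loop ends.
It contains $x_0$.
Suppose that it contains $x_i$ for some $i<p$.
By Lemma~\ref{lem:cover}, $x_{i+1}$ lies on some $P_j$.
If $x_{i+1}$ were not in $A$, the triple $(x_i,j,x_{i+1})$ would satisfy the loop condition.
Hence $x_{i+1}\in A$.
It follows that $x_p\in A$, and the test at line 8 succeeds.
\end{proof}

We define $\Pi'$ as follows.
If $u\notin W$ or $\Pi(u,v)\ne\bot$, let $\Pi'(u,v)=\Pi(u,v)$.
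Otherwise run {\sf Search}$(u,v,C)$ for the components $C$ of $H-X'$ in turn.
Let $\Pi'(u,v)$ be the path obtained from the first successful run, or $\bot$ if there is none.

\begin{lemma}\label{lem:table}
$\Pi'$ is a path table, and $\Pi'(u,v)\ne\bot$ whenever $u\in W$ and $G$ has an $X'$-free path from $u$ to $v$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:search}.
Consider an $X'$-free path from $u\in W$ to $v$.
By (S1) it lies in $W$.
If it has no inner vertex, it is also $X$-free, and $\Pi'(u,v)=\Pi(u,v)\ne\bot$.
Otherwise its inner vertices form a path of $H-X'$, so they lie in one component $C$.
Then {\sf Search}$(u,v,C)$ succeeds.
\end{proof}

\subsection{New Forest}

List the edges of all paths $\Pi'(x,v)\ne\bot$ with $x\in X'$ and $v\in V$, one path after another.
This list is grounded at $X'$, so Lemma~\ref{lem:list} gives an out-forest with root set $X'$.
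To obtain $F'$, give each vertex of $X'$ the parent that it has in $F$, if it has one.
This parent is again in $X'$.

\begin{lemma}\label{lem:round}
$(F',M',\Pi')$ is a skeleton, and it can be computed from $G$, $s$, $k$ and $(F,M,\Pi)$ by a $k$-efficient algorithm.
\end{lemma}

\begin{proof}
Following parents in $F'$ leads from any vertex into $X'$, and then along $F$ to a root of $F$.
So $F'$ is an out-forest of $G$, and its roots are the roots of $F$ that lie in $X'$.
One of them is $s$.

We show that $W'=V(F')$ is the set of vertices reachable from $X'$ in $G$.
Every vertex of $W'$ is reachable from $X'$ by construction.
Conversely, take a path from $X'$ to a vertex $v$, and let $x$ be its last vertex in $X'$.
The part from $x$ to $v$ is $X'$-free and $x\in W$.
So $\Pi'(x,v)\ne\bot$ by Lemma~\ref{lem:table}, and $v\in W'$.
In particular no edge leaves $W'$, which completes (S1).
Also $W'\subseteq W$, because $X'\subseteq W$ and no edge leaves $W$.

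Vertices of $X'$ have the same root paths in $F$ and in $F'$.
Hence $\anc_{F'}(M')=X'$.
Every root of $F'$ lies in $X'$, so it is an ancestor of a vertex of $M'$.
This gives (S2).
Condition (S3) follows from Lemma~\ref{lem:table}, since $W'\subseteq W$ and $\anc_{F'}(M')=X'$.

The computation is a chain of three subroutines, each of which also copies its input to its output.
The first computes $M'$ and $X'$, and is $k$-efficient by Lemma~\ref{lem:pathsep}.
The second computes $\Pi'$ with $O(n^3)$ calls to {\sf Search} and to the path extraction of Lemma~\ref{lem:search}.
These calls read $\Pi$ but never $\Pi'$, so they are independent and reuse the same space.
The third computes $F'$ in log-space.
At the end we discard everything except $G$, $s$, $k$ and the new skeleton.
\end{proof}

\subsection{The Whole Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Let $F_0$ be the forest on $V$ without edges, and let $M_0=V$.
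Let $\Pi_0(u,v)$ be the one-vertex path if $u=v$, the edge $(u,v)$ if it is in $E$, and $\bot$ otherwise.
A $V$-free path has at most one edge, so $(F_0,M_0,\Pi_0)$ is a skeleton.
It is computable in log-space.

Apply Lemma~\ref{lem:round} $d=\lceil\log n/\log k\rceil$ times, obtaining $(F_d,M_d,\Pi_d)$.
By \eqref{eq:shrink}, $|M_d|-1\le(n-1)/k^d<1$, so $M_d=\{s\}$.
By (S1) and (S2), $F_d$ is a single directed tree rooted at $s$, and no edge of $G$ leaves its vertex set.
Hence its vertices are exactly those reachable from $s$.
We output $F_d$.

The input of every round has $O(n^3\log n)$ bits.
With its input on the input tape, every round takes at most $n^c$ time and $O(k^5\log n)$ space, where the constants depend neither on $k$ nor on the round.
By Lemma~\ref{lem:compose}, the whole chain runs in $n^{O(d)}$ time and $O(dk^5\log n)$ space.
Finally, $d\le2\log n/\log k$ because $k\le n$.
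\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Decreasing $\eps$ by a factor of at most $2$, we may assume that $1/\eps$ is an integer.
Run the algorithm of Theorem~\ref{thm:tradeoff} with $k=\lceil n^{\eps/6}\rceil$, and accept if $t$ appears in its output.
We have $\log n/\log k\le6/\eps$.
So the time is $n^{O(1/\eps)}$, and the space is $O(\eps^{-1}n^{5\eps/6}\log n)$, which is $O(n^\eps)$ for constant $\eps$.
\end{proof}

A bound that holds for every $\eps$ survives log-space reductions, as observed in \cite{ct}.
We therefore also improve the known bounds of $\tldO(\sqrt n)$ for bounded genus \cite{gjt} and $O(n^{1/2+\eps})$ for $K_{3,3}$-minor-free and $K_5$-minor-free graphs \cite{cptvy}.

\begin{corollary}
For every constant $\eps>0$, directed reachability can be decided in polynomial time and $O(n^\eps)$ space for graphs given with an embedding on a fixed surface, for $K_{3,3}$-minor-free graphs, and for $K_5$-minor-free graphs.
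\end{corollary}

\begin{proof}
Each of these problems is log-space reducible to directed planar reachability.
This was shown by Kyn\v{c}l and Vysko\v{c}il \cite{kv} for the first class, and by Thierauf and Wagner \cite{tw} for the other two.
The resulting planar graphs have at most $n^c$ vertices for a constant $c$.
Use Theorem~\ref{thm:main} with exponent $\min(1,\eps/c)$, and Lemma~\ref{lem:compose}.
\end{proof}

\section{Conclusion}

We have shown that polynomial time and $O(n^\eps)$ space suffice for reachability in directed grid and planar graphs, for every $\eps>0$.
One consequence is that if planar reachability is NL-complete under log-space reductions, then every problem in NL has such algorithms, and Wigderson's question has a positive answer.

The exponent of our running time grows as $\eps$ decreases, because each round multiplies the time by a polynomial in $n$.
For $k=2$, Theorem~\ref{thm:tradeoff} gives the bounds of Savitch's algorithm.
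We leave open whether a single polynomial-time algorithm can solve grid graph reachability in $n^{o(1)}$ space, or even in polylogarithmic space.
It would also be interesting to treat graphs that exclude an arbitrary fixed minor.
The construction of Section~\ref{sec:apply} works for any class closed under taking subgraphs for which Lemma~\ref{lem:pathsep} holds.

\end{document}
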